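\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Progression-free sets that are Gowers uniform of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gowers and Green asked whether, for some $s=s(k)$, a subset of $\Z_N$ whose
normalized indicator $\nu$ satisfies $\|\nu-1\|_{U^s}=o(1)$ must contain a
$k$-term arithmetic progression. We show that the answer is no for every
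$k\ge3$: for each $s$ there are such sets, of Behrend-type density, with no
three-term progression. More generally, a set with no $k$-term progression
can contain the expected number of copies of every linear or polynomial
configuration that does not itself contain a $k$-term progression. We also
show that the relative Szemer\'edi theorem of Conlon, Fox and Zhao becomes
false if the largest of its linear forms conditions is omitted. In the other
direction, a saving of any fixed power of the density, in a Gowers norm of
high enough order, does imply the relative Szemer\'edi theorem.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-AP} in an abelian group is a tuple $(x,x+d,\dots,x+(k-1)d)$ with
$d\neq0$. We always assume $k\ge3$. We write $\Z_N=\Z/N\Z$, and in this
notation $N$ is always prime. For a nonempty subset $S$ of a finite abelian
group $G$, put $\nu_S=(|G|/|S|)1_S$. The Gowers norms of
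$f\colon G\to\mathbb R$ are defined by
\[
 \|f\|_{U^s}^{2^s}=\E_{x\in G,\,h\in G^s}\prod_{\omega\in\{0,1\}^s}
 f(x+\omega\cdot h).
\]
They satisfy the triangle inequality, and
$|\E f|=\|f\|_{U^1}\le\|f\|_{U^2}\le\cdots$; see \cite[Chapter 11]{TV}.

\subsection{The question and previous work}

The relative Szemer\'edi theorem of Green and Tao \cite{GT} says that if
$S\subseteq\Z_N$ is sufficiently pseudorandom, then every subset of $S$ of
positive relative density contains a $k$-AP. Conlon, Fox and Zhao \cite{CFZ}
reduced the pseudorandomness hypothesis to an explicit finite list of linear
forms conditions. Gowers \cite{Go} and Green asked whether the condition
$\|\nu_S-1\|_{U^s}=o(1)$ is enough when $s$ is large in terms of $k$; see
\cite[Section 7]{CFZ}.

Dodos and Kanellopoulos \cite{DK}, who also record this problem, proved that
this condition suffices for two other parts of the Green--Tao method: dense
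models in the Gowers norms, and the relative inverse theorem. For
progressions, even the weakest form of the problem has remained open.

\begin{question}[Gowers, Green; see {\cite[Section 2]{BB}}]
Given $k$, is there an $s$ such that $\|\nu_S-1\|_{U^s}=o(1)$ forces
$S\subseteq\Z_N$ to contain at least one $k$-AP?
\end{question}

The best previous results are as follows, where $\alpha=|S|/N$.
\begin{itemize}
\item Conlon, Fox and Zhao \cite{CFZ2} showed that the stronger hypothesis
$\|\nu_S-1\|_{U^{k-1}}=o(\alpha^{k-1})$ implies the relative Szemer\'edi
theorem.
\item Bennett and Bohman \cite{BB} constructed $k$-AP-free sets with
$\|\nu_S-1\|_{U^s}=o(1)$ when $k=2^{s-1}+1$. For $k=3$ this rules out only
$s=2$.
\item Shao \cite{Sh} recently refuted the \emph{counting} form of the problem.
For every $s$ he constructed sets with $\|\nu_S-1\|_{U^s}=o(1)$ and
$o(\alpha^3N^2)$ three-term progressions. He left open the existence of
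progressions, both in $S$ and in its relatively dense subsets. He also
observed that in $\F_3^n$ both existence questions have a \emph{positive}
answer with $s=5$, by the cap set theorem \cite{EG}.
\end{itemize}
A related counting counterexample for graphs was found earlier by Sah,
Sawhney, Tidor and Zhao \cite{SSTZ}.

\subsection{New results}

Our first theorem answers the Question in the negative for every $k\ge3$. It
therefore also settles both of Shao's questions for $\Z_N$.

\begin{thm}\label{t:main}
For every $s\ge2$ there are $c,C>0$ such that, for every sufficiently large
prime $N$, there is a set $A\subseteq\Z_N$ containing no $3$-AP with
\[
 |A|\ge Ne^{-C\sqrt{\log N}}
 \qquad\text{and}\qquad
 \|\nu_A-1\|_{U^s}\le(\log N)^{-c}.
\]
\end{thm}

The phenomenon is not special to cubes. A \emph{system} is a finite set
$\Psi\subseteq\Z[x_1,\dots,x_d]$ of nonconstant polynomials. Put
\[
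 \Lambda_\Psi(\nu)=\E_{x\in\Z_N^d}\prod_{\psi\in\Psi}\nu(\psi(x)).
\]
Since $\Psi$ is a subset of an abelian group, it makes sense to speak of the
$k$-APs in $\Psi$. In the next two theorems $N\to\infty$ through the primes,
and $\alpha_N$ is any sequence with
\begin{equation}\label{e:density}
 \alpha_N=N^{-o(1)}
 \qquad\text{and}\qquad
 \log(1/\alpha_N)/\sqrt{\log N}\to\infty .
\end{equation}

\begin{thm}\label{t:all}
For each $k\ge3$ there are $k$-AP-free sets $A_N\subseteq\Z_N$ of density
$(1+o(1))\alpha_N$ such that, for every system $\Psi$,
\[
 \Lambda_\Psi(\nu_{A_N})\longrightarrow
 \begin{cases}
 1&\text{if $\Psi$ contains no $k$-AP},\\
 0&\text{otherwise.}
 \end{cases}
\]
In particular, $\|\nu_{A_N}-1\|_{U^s}\to0$ for every $s$.
\end{thm}

Next we allow hypotheses that do involve progressions. The system used by
Conlon, Fox and Zhao is
\[
 \Psi_k=\Big\{\psi_{j,\omega}=\sum_{i=1}^k(i-j)x_i^{(\omega_i)}
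 \;:\;1\le j\le k,\ \omega\in\{0,1\}^k\Big\}.
\]
It consists of $k2^{k-1}$ forms in the $2k$ variables $x_i^{(0)},x_i^{(1)}$.
They prove the relative Szemer\'edi theorem under the \emph{$k$-linear forms
condition}, which says that $\Lambda_\Psi(\nu)\to1$ for every
$\Psi\subseteq\Psi_k$ \cite[Definition 2.2 and Theorem 2.4]{CFZ}.

Call a system $\Psi$ \emph{collapsible} if, for every nonempty family of
$k$-APs in $\Psi$ (regarded as $k$-element sets), some member of $\Psi$ lies
in exactly one progression of the family. Systems with no $k$-AP are
collapsible, and so is a single $k$-AP.

\begin{thm}\label{t:cfz}
Let $k\ge3$ and $r\ge2$ be integers. There are sets
$A_N\subseteq S_N\subseteq\Z_N$, with $S_N$ of density $(1+o(1))\alpha_N$,
such that:
\begin{enumerate}
\item[(i)] $A_N$ contains no $k$-AP, and $|A_N|/|S_N|\to1/r$;
\item[(ii)] $\Lambda_\Psi(\nu_{S_N})\to1$ for every collapsible system
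$\Psi$, and in particular for every proper subsystem of $\Psi_k$;
\item[(iii)] $\Lambda_{\Psi_k}(\nu_{S_N})\to1+(r-1)^{-k2^{k-1}}$.
\end{enumerate}
\end{thm}

So the single condition $\Lambda_{\Psi_k}(\nu)\to1$ cannot be dropped from the
Conlon--Fox--Zhao theorem. It cannot even be relaxed to
$|\Lambda_{\Psi_k}(\nu)-1|\le\eta$ with $\eta=\eta(k)>0$. This remains so if
one also assumes Gowers uniformity of every order.

All three theorems follow from one result, which says that the behaviour of a
sparse random set on $k$-APs can be prescribed at will. Let $\Sigma$ be a
finite set of colours and let $w\colon\Sigma^k\to[0,\infty)$. For a finite
subset $F$ of an abelian group and a colouring $\kappa\colon F\to\Sigma$, put
\[
 W(F,\kappa)=\prod_{(x_0,\dots,x_{k-1})}
 w\big(\kappa(x_0),\dots,\kappa(x_{k-1})\big),
\]
where the product is over all (ordered) $k$-APs in $F$. Empty products equal
$1$. Let $\beta_k(G)$ be the largest density of a $k$-AP-free subset of $G$.
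Behrend's construction \cite{Be} gives
\begin{equation}\label{e:behrend}
 \beta_k(\Z_N)\ge\beta_3(\Z_N)\ge e^{-O(\sqrt{\log N})}.
\end{equation}

\begin{thm}\label{t:local}
Fix $m\ge k\ge3$, $\Sigma$ and $w$. There is a constant $C\ge1$ with the
following property. Let $0<\eps\le1/2$, let $G$ be a finite field of
characteristic at least $k$ with $|G|\ge\eps^{-C}$, and let
\[
 0<p\le\beta_k(G)^C\exp(-\eps^{-C}).
\]
Then there are random pairwise disjoint sets $S_\sigma\subseteq G$
$(\sigma\in\Sigma)$ such that, for every $F\subseteq G$ with $|F|\le m$ and
every $\kappa\colon F\to\Sigma$,
\[
 \Big|\PP\big(x\in S_{\kappa(x)}\text{ for all }x\in F\big)
 -W(F,\kappa)p^{|F|}\Big|\le\eps\,W(F,\kappa)p^{|F|}.
\]
In particular, with probability one there is no $k$-AP in
$S_{\sigma_0}\times\dots\times S_{\sigma_{k-1}}$ whenever
$w(\sigma_0,\dots,\sigma_{k-1})=0$.
\end{thm}

With one colour and $w=0$, this is a random $k$-AP-free set that contains each
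$k$-AP-free set $F$ of size at most $m$ with probability $(1\pm\eps)p^{|F|}$.

Finally we give a positive result. If $\alpha$ is the density of the set in
Theorem \ref{t:main}, then $\|\nu_A-1\|_{U^s}\le(\log(1/\alpha))^{-c}$. The
logarithm cannot be replaced by a power of $\alpha$ that is independent of $s$.

\begin{thm}\label{t:power}
For every $k\ge3$ and $\gamma>0$ there is an $s$ such that the following
holds. If $S\subseteq\Z_N$ has density $\alpha$ and
$\|\nu_S-1\|_{U^s}=o(\alpha^\gamma)$, then $\nu_S$ satisfies the $k$-linear
forms condition. Hence the relative Szemer\'edi theorem for $k$-APs holds in
$S$.
\end{thm}

Section \ref{s:further} gives consequences for hypergraphs and for vector
spaces over finite fields.

\subsection{Idea of the construction}

Consider one colour, $w=0$ and $G=\Z_N$. Cut $G$ into about $q$ intervals, and
let $o$ be the one containing $0$. One can choose a random-looking union $D$
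of intervals so that no $k$-AP starts in $o$ and has all its other terms in
$D$. Take $L$ independent copies $D_\ell$ and $L$ random affine maps
$\phi_\ell$. Give $x$ the \emph{label} $\ell$ if
\[
 \phi_\ell(x)\in o
 \qquad\text{and}\qquad
 \phi_{\ell'}(x)\in D_{\ell'}\quad\text{for all }\ell'\neq\ell .
\]
After removing a few intervals from each $D_\ell$, all terms of any $k$-AP of
labelled points must have the same label. So we may intersect each label class
with its own independent random $k$-AP-free set, and the union is still
$k$-AP-free.

The conditions $\phi_{\ell'}(x)\in D_{\ell'}$ distort correlations by about
$L/q$ in total. The normalized weight of the event that $n\ge2$ given points
share a label is at most about $q^{n-2}/L^{n-1}$. Both are small when $L$ is a
little smaller than $q$. Hence the operation contracts whatever correlations
the input set had. Starting from a random translate of a Behrend set, we
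iterate it $O(\sqrt{\log N})$ times.

Products of many nearly neutral constraints also appear in \cite{SSTZ,Sh},
where they lower a count. The new ingredients here are the labels, which
exclude progressions exactly, and the contraction argument.

\section{Cells and patterns}\label{s:cells}

In Sections \ref{s:cells}--\ref{s:iterate} we fix $k,m,\Sigma,w$, and all
constants depend only on these. Let $G$ be a field with $N$ elements and
characteristic $P\ge k$, and let $\mu$ be its uniform probability measure.

Let $1\le q\le N$. Identify $G$ additively with $\F_P^n$. Choose
$1\le t\le n$ with $P^{t-1}\le q\le P^t$, and put
$h=\lfloor P^t/q\rfloor\in[1,P]$. Partition $\{0,\dots,P-1\}$ into intervals
with between $h$ and $2h$ elements. A \emph{cell} is a subset of $G$ obtained
by fixing the first $t-1$ coordinates and restricting the $t$-th coordinate to
one of these intervals. (For $G=\Z_N$, cells are just intervals.) The cells
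partition $G$, and each has measure between $1/(2q)$ and $2/q$.

Let $\pi(x)$ be the cell containing $x$, and let $o=\pi(0)$. Put
\[
 I_j=\{0\}^{t-1}\times\{-jh,\dots,jh\}\times\F_P^{n-t}.
\]
Then $\mu(I_j)=O(j/q)$, and two points of the same cell differ by an element
of $I_2$.

A \emph{pattern} is a tuple of cells of the form
\[
 (u_1,\dots,u_{k-1})=\big(\pi(z+e),\pi(z+2e),\dots,\pi(z+(k-1)e)\big),
 \qquad z\in o,\ e\in G.
\]
It is \emph{degenerate} if $o,u_1,\dots,u_{k-1}$ are not all distinct. A cell
is \emph{bad} if it is an entry of a degenerate pattern, and \emph{good}
otherwise.

\begin{lem}\label{l:cells}
\begin{enumerate}
\item[(i)] Every cell is an entry of $O(1)$ patterns.
\item[(ii)] There are $O(1)$ bad cells.
\item[(iii)] If $z_0\in o$ and $(\pi(z_1),\dots,\pi(z_{k-1}))$ is a pattern,
then $z_{j-1}-2z_j+z_{j+1}\in I_8$ for $1\le j\le k-2$.
\end{enumerate}
\end{lem}

\begin{proof}
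Call a set \emph{small} if it is covered by $O(1)$ translates of $I_1$. Cells
are small, sums and differences of small sets are small, and a small set meets
$O(1)$ cells.

If $X$ is small and $1\le j<k$, then $\{e:je\in X\}$ is small. Since $j$ is
invertible, it is enough to check this for $X=I_1$. In that case the first
$t-1$ coordinates of $e$ vanish, and its $t$-th coordinate $e_t\in[0,P)$
satisfies $|je_t-iP|\le h$ for an integer $i$ with $|i|\le k$. So $e_t$ lies
within $h$ of one of $O(1)$ numbers.

Now let $(z,e)$ define a pattern. If its $j$-th entry is a given cell $u$,
then $je\in u-o$. If it is degenerate, then $je\in I_2$ for some $1\le j<k$.
In either case $e$ is confined to a small set. Hence so is each $z+ie$ with
$1\le i<k$, and there are $O(1)$ possible patterns. This proves (i) and (ii).

For (iii), if $(z,e)$ defines the pattern, then $z_j-(z+je)\in I_2$ for
$0\le j<k$. Now take second differences.
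\end{proof}

Let $\cN(u)$ consist of $u$ and all cells that occur in a pattern together
with $u$. The relation $v\in\cN(u)$ is symmetric, and $|\cN(u)|=O(1)$. Hence,
for each $u$, there are only $O(1)$ cells $v$ with
$\cN(u)\cap\cN(v)\ne\emptyset$.

\section{A single test}\label{s:test}

Let $\delta>0$ be sufficiently small and let $q$ be sufficiently large. A
\emph{test of colour $\tau\in\Sigma$} consists of the following independent
random variables:
\begin{itemize}
\item two uniform elements $a,b\in G$;
\item for each cell $u$ and colour $\sigma$, a variable
$\xi(u,\sigma)\in\{0,1\}$ with mean $\delta$.
\end{itemize}
Write $\phi(x)=\pi(ax+b)$. For $x\ne y$, the points $ax+b$ and $ay+b$ are
independent and uniform.

For a good cell $u$ and a colour $\sigma$, define
\begin{equation}\label{e:Y}
 Y(u,\sigma)=\xi(u,\sigma)\prod w(\tau,\sigma,\sigma_2,\dots,\sigma_{k-1}).
\end{equation}
The product is over all patterns $(u,u_2,\dots,u_{k-1})$ beginning with $u$,
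and all colours $\sigma_2,\dots,\sigma_{k-1}$, such that
$\xi(u_j,\sigma_j)=1$ for $2\le j\le k-1$.

By Lemma \ref{l:cells}(i), $0\le Y(u,\sigma)\le O(1)$. Also, $Y(u,\sigma)$
depends only on the $O(1)$ variables $\xi(v,\cdot)$ with $v\in\cN(u)$. If
$\xi(u,\sigma)=1$ and the rest of these variables vanish, then the product in
\eqref{e:Y} is empty, because $u_2\neq u$ when $u$ is good. Hence
\[
 Z(u,\sigma):=\E\,Y(u,\sigma)=\delta(1+O(\delta)).
\]
Let $\theta=1-O(1/q)$ be the total measure of the good cells. Define
\[
 H(x)=\frac{1_{\phi(x)=o}}{\mu(o)},\qquad
 g(x,\sigma)=
 \begin{cases}
 \dfrac{Y(\phi(x),\sigma)}{\theta\,Z(\phi(x),\sigma)}
   &\text{if $\phi(x)$ is good},\\[2mm]
 0&\text{if $\phi(x)$ is bad}.
 \end{cases}
\]
For all $x$ and $\sigma$ we have
\begin{equation}\label{e:means}
 \E H(x)=\E g(x,\sigma)=1,\qquad 0\le H\le2q,\qquad 0\le g\le O(1/\delta).
\end{equation}

\begin{lem}\label{l:support}
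Let $(x_0,\dots,x_{k-1})$ be a $k$-AP, and let
$w(\tau,\sigma_1,\dots,\sigma_{k-1})=0$. Suppose that $H(x_0)>0$, and that for
each $i\ge1$ at least one of $H(x_i)$ and $g(x_i,\sigma_i)$ is positive. Then
$g(x_i,\sigma_i)=0$ for all $i\ge1$.
\end{lem}

\begin{proof}
Put $u_i=\phi(x_i)$. Since $u_0=o$, the tuple $(u_1,\dots,u_{k-1})$ is a
pattern. If it is degenerate, all its entries are bad and we are done.

Otherwise, for each $i\ge1$ we have $u_i\neq o$, so $H(x_i)=0$ and
$g(x_i,\sigma_i)>0$. Thus $u_i$ is good and $\xi(u_i,\sigma_i)=1$. But then
$Y(u_1,\sigma_1)$ contains the factor
$w(\tau,\sigma_1,\dots,\sigma_{k-1})=0$, contradicting $g(x_1,\sigma_1)>0$.
\end{proof}

\begin{lem}\label{l:test}
Let $F\subseteq G$ with $|F|\le m$, and let $\kappa\colon F\to\Sigma$. For
$J\subseteq\kappa^{-1}(\tau)$ put
\[
 E(J)=\E\prod_{x\in J}H(x)\prod_{y\in F\setminus J}g(y,\kappa(y)).
\]
Let $W_x$ be the product of those factors of $W(F,\kappa)$ that come from
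$k$-APs with first term $x$. Then:
\begin{enumerate}
\item[(a)] $E(\emptyset)=1+O(\delta^{-m}/q)$;
\item[(b)] $E(\{x\})=W_x+O(\delta+\delta^{-m}/q)$ if $\kappa(x)=\tau$;
\item[(c)] $E(J)=O(\delta^{-m}q^{|J|-2})$ if $|J|\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
In all cases the product of the factors $g$ is $O(\delta^{-m})$.

(a) By pairwise independence and Lemma \ref{l:cells}, with probability
$1-O(1/q)$ the cells $\phi(y)$, $y\in F$, are good and the sets $\cN(\phi(y))$
are pairwise disjoint. Given such $a$ and $b$, the factors $g(y,\kappa(y))$
are independent, each with mean $1/\theta=1+O(1/q)$. The remaining $a,b$
contribute $O(\delta^{-m}/q)$.

(b) Put $F'=F\setminus\{x\}$. Then $E(\{x\})$ is the expectation of
$\prod_{y\in F'}g(y,\kappa(y))$ conditioned on $z:=ax+b\in o$. Under this
conditioning $a$ is still uniform and independent of $z$, and
$ay+b=z+a(y-x)$. We claim that the following hold with conditional
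probability $1-O(1/q)$.
\begin{enumerate}
\item[(1)] The cells $\phi(y)$, $y\in F'$, are good and distinct.
\item[(2)] For all $y_1,\dots,y_{k-1}\in F'$, the tuple
$(\phi(y_1),\dots,\phi(y_{k-1}))$ is a pattern if and only if
$(x,y_1,\dots,y_{k-1})$ is a $k$-AP.
\end{enumerate}
For (1), each $ay+b$ is uniform, and $\phi(y)=\phi(y')$ requires
$a(y-y')\in I_2$. In (2), the ``if'' direction always holds. If
$(x,y_1,\dots,y_{k-1})$ is not a $k$-AP then, since $y_1\ne x$, one of its
second differences $\Delta$ is nonzero. By Lemma \ref{l:cells}(iii), we obtain
a pattern only if $a\Delta\in I_8$, which has probability $O(1/q)$. There are
$O(1)$ tuples, so the claim follows.

Fix $a,b$ satisfying (1) and (2). The product
$\prod_{y\in F'}Y(\phi(y),\kappa(y))$ is $O(1)$. It vanishes unless
$\xi(\phi(y),\kappa(y))=1$ for all $y\in F'$, an event of probability
$\delta^{|F'|}$. Given this event, with probability $1-O(\delta)$ all the
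other variables $\xi$ on which the product depends are zero. In that case, by
(1) and (2), the factors $w$ in the product correspond bijectively to the
$k$-APs in $F$ with first term $x$. Since $\kappa(x)=\tau$, the product then
equals $W_x$. So its expectation over $\xi$ is
$\delta^{|F'|}(W_x+O(\delta))$.

Dividing by the normalizing factors $\theta Z$ gives $W_x+O(\delta+1/q)$. The
remaining $a,b$ contribute $O(\delta^{-m}/q)$.

(c) Two given points of $J$ are both mapped to $o$ with probability
$\mu(o)^2$. Hence $\E\prod_{x\in J}H(x)\le\mu(o)^{2-|J|}\le(2q)^{|J|-2}$.
\end{proof}

\section{Contraction, and the proof of Theorem \ref{t:local}}\label{s:iterate}

All probability spaces below are finite. Call a random function
$\nu\colon G\times\Sigma\to[0,\infty)$ \emph{admissible} if:
\begin{itemize}
\item $\E\,\nu(x,\sigma)=1$ for every fixed $x$ and $\sigma$;
\item in every outcome, $\prod_{i}\nu(x_i,\sigma_i)=0$ whenever
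$(x_0,\dots,x_{k-1})$ is a $k$-AP and $w(\sigma_0,\dots,\sigma_{k-1})=0$.
\end{itemize}
Let $\|\nu\|_\infty$ be the largest value of $\nu$ in any outcome. Put
\[
 K_\nu(F,\kappa)=\E\prod_{x\in F}\nu(x,\kappa(x)),\qquad
 R(\nu)=\max_{1\le|F|\le m}\ \max_\kappa\ K_\nu(F,\kappa)^{1/|F|}.
\]
For admissible $\nu$ we have $R(\nu)\ge1$.

\begin{prop}\label{p:step}
There is a constant $C_0$ with the following property. Let $T\ge C_0$ be an
integer with $T^{m^2+m+1}\le N$, and let $\nu$ be admissible. Then there is an
admissible $\nu'$ with $\|\nu'\|_\infty\le\exp(T^{C_0})\|\nu\|_\infty$ and
\begin{equation}\label{e:step}
 |K_{\nu'}(F,\kappa)-W(F,\kappa)|\le\frac{C_0}{T}\,R(\nu)^{|F|}
\end{equation}
for all $F\subseteq G$ with $|F|\le m$ and all $\kappa\colon F\to\Sigma$.
\end{prop}

\begin{proof}
Set
\[
 \delta=1/T,\qquad L=T^{m^2},\qquad q=T^{m+1}L.
\]
For each colour $\sigma$ take a set $\cL_\sigma$ of $L$ labels, and let $\cL$
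be the disjoint union of these sets. For each $\ell\in\cL_\sigma$ take a test
$(H_\ell,g_\ell)$ of colour $\sigma$ and a copy $\nu_\ell$ of $\nu$. All tests
and copies are independent. Define
\begin{equation}\label{e:def}
 \nu'(x,\sigma)=\frac1L\sum_{\ell\in\cL_\sigma}\nu_\ell(x,\sigma)\,H_\ell(x)
 \prod_{\ell'\in\cL\setminus\{\ell\}}g_{\ell'}(x,\sigma).
\end{equation}
By \eqref{e:means} and independence, $\E\,\nu'(x,\sigma)=1$. Also
$\|\nu'\|_\infty\le2q\,(O(T))^{|\Sigma|L}\|\nu\|_\infty$, which gives the
stated bound.

\emph{Admissibility.} Suppose that $(x_0,\dots,x_{k-1})$ is a $k$-AP, that
$w(\sigma_0,\dots,\sigma_{k-1})=0$, and that $\nu'(x_i,\sigma_i)>0$ for all
$i$. For each $i$ choose $\ell_i\in\cL_{\sigma_i}$ whose summand in
$\nu'(x_i,\sigma_i)$ is positive. Lemma \ref{l:support} applies to the test
$\ell_0$, and gives $g_{\ell_0}(x_i,\sigma_i)=0$ for all $i\ge1$. This forces
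$\ell_i=\ell_0$ for all $i$. But then $\nu_{\ell_0}(x_i,\sigma_i)>0$ for all
$i$, contradicting the admissibility of $\nu$.

\emph{Correlations.} Expand the product defining $K_{\nu'}(F,\kappa)$. The
terms are indexed by the $L^{|F|}$ maps $\lambda\colon F\to\cL$ with
$\lambda(x)\in\cL_{\kappa(x)}$. Write $J_\ell=\lambda^{-1}(\ell)$, and let
$E_\ell$ be the quantity of Lemma \ref{l:test} for the test $\ell$. By
independence,
\begin{equation}\label{e:expand}
 K_{\nu'}(F,\kappa)=L^{-|F|}\sum_\lambda\prod_{\ell\in\cL}
 E_\ell(J_\ell)\,K_\nu(J_\ell,\kappa|_{J_\ell}).
\end{equation}
Here $K_\nu(J_\ell,\kappa|_{J_\ell})=1$ when $|J_\ell|\le1$. There are at most
$|\Sigma|L$ labels with $J_\ell=\emptyset$. By Lemma \ref{l:test}(a), together
they contribute a factor $1+O(LT^m/q)=1+O(1/T)$.

A proportion $1-O(1/L)$ of the maps $\lambda$ are injective. For each of them,
Lemma \ref{l:test}(b) shows that the product in \eqref{e:expand} is
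\[
 (1+O(1/T))\prod_{x\in F}\big(W_x+O(1/T)\big)=W(F,\kappa)+O(1/T).
\]
So the injective maps contribute $W(F,\kappa)+O(1/T)$ to \eqref{e:expand}.

Now fix a partition $\Pi$ of $F$ with at least one part of size at least two.
At most $L^{|\Pi|}$ maps $\lambda$ have $\Pi$ as their partition into nonempty
fibres. By Lemma \ref{l:test}, their total contribution to \eqref{e:expand} is
at most
\[
 O\big(R(\nu)^{|F|}\big)\prod_{J\in\Pi,\ |J|\ge2}T^mq^{|J|-2}L^{1-|J|}.
\]
Each factor in this product satisfies
\[
 T^m(q/L)^{|J|-2}L^{-1}\le T^{m+(m+1)(m-2)-m^2}=T^{-2}.
\]
There are $O(1)$ partitions $\Pi$, so \eqref{e:step} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Write $\beta=\beta_k(G)$, and let $B\subseteq G$ be a $k$-AP-free set of
density $\beta$. With $z\in G$ uniform, the function
$\nu^{(0)}(x,\sigma)=\beta^{-1}1_{B+z}(x)$ is admissible, and
$R(\nu^{(0)})\le\|\nu^{(0)}\|_\infty=1/\beta$.

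Let $W_0\ge1$ be a constant with $W(F,\kappa)\le W_0$ whenever $|F|\le m$.
Apply Proposition \ref{p:step} repeatedly with $T=\lceil2^mC_0\rceil$ to obtain
$\nu^{(1)},\nu^{(2)},\dots$. Write $R_i=R(\nu^{(i)})$. For $1\le|F|\le m$,
\eqref{e:step} gives
\[
 K_{\nu^{(i+1)}}(F,\kappa)\le W_0+2^{-m}R_i^{|F|}\le(W_0+R_i/2)^{|F|}.
\]
Hence $R_{i+1}\le W_0+R_i/2$. For $D=\lceil\log_2(1/\beta)\rceil$ we therefore
have
\[
 R_D\le2W_0+1,\qquad\|\nu^{(D)}\|_\infty\le\beta^{-1}e^{O(D)}.
\]

Apply the proposition once more, now with $T=\lceil C_1/\eps\rceil$ for a
large constant $C_1$. All these applications are allowed if $N\ge\eps^{-C}$
and $C$ is large. We obtain an admissible $\nu$ with
\[
 \|\nu\|_\infty\le\beta^{-O(1)}\exp(\eps^{-O(1)}),\qquad
 |K_\nu(F,\kappa)-W(F,\kappa)|\le C_0(2W_0+1)^m\eps/C_1 .
\]
If $W(F,\kappa)=0$, then $K_\nu(F,\kappa)=0$ by admissibility. The nonzero
values of $W(F,\kappa)$ with $|F|\le m$ are bounded below by a positive
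constant. So for large $C_1$ we have $|K_\nu-W|\le\eps W$ in all cases.

If $C$ is large, then $p|\Sigma|\,\|\nu\|_\infty\le1$. Given $\nu$, treat the
points $x\in G$ independently: put $x$ into $S_\sigma$ with probability
$p\,\nu(x,\sigma)$, and into no set with the remaining probability. The
probability in the theorem is then $p^{|F|}K_\nu(F,\kappa)$, as required.
\end{proof}

\section{Counting configurations}

\begin{lem}\label{l:second}
Let $(S_\sigma)$ be as in Theorem \ref{t:local}, and put $N=|G|$. Let
$\Psi\subseteq G[x_1,\dots,x_d]$ consist of at most $m/2$ nonconstant
polynomials of degree at most $m$. For $\kappa\colon\Psi\to\Sigma$ put
\[
 X(\Psi,\kappa)=p^{-|\Psi|}N^{-d}\,
 \#\{x\in G^d:\psi(x)\in S_{\kappa(\psi)}\text{ for all }\psi\in\Psi\}.
\]
Then $\E\big(X(\Psi,\kappa)-W(\Psi,\kappa)\big)^2=O(\eps+p^{-m}/N)$, with an
implied constant depending only on $k,m,\Sigma,w$.
\end{lem}

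\begin{proof}
Consider the nonzero polynomials of the form $\psi-\psi'$ or
$\psi-2\psi'+\psi''$, with $\psi,\psi',\psi''\in\Psi$. By the Schwartz--Zippel
lemma, for all but a proportion $O(1/N)$ of $x\in G^d$ none of them vanishes
at $x$. For such $x$, evaluation at $x$ is injective on $\Psi$, and it matches
the $k$-APs of $\Psi$ bijectively with those of its image. Theorem
\ref{t:local} therefore gives
\begin{equation}\label{e:first}
 \E X(\Psi,\kappa)=W(\Psi,\kappa)+O(\eps+p^{-m}/N).
\end{equation}
This argument needs only $|\Psi|\le m$.

The square $X(\Psi,\kappa)^2$ is the corresponding count for the union of two
copies of $\Psi$ in disjoint sets of variables. The copies are disjoint
because the polynomials are nonconstant. A relation $\psi-2\psi'+\psi''=0$
cannot involve both copies: one of its three terms would be alone in its copy,
and so would be constant, as the characteristic is odd. Hence every $k$-AP in
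the union lies in one copy, and the union has weight $W(\Psi,\kappa)^2$.
Applying \eqref{e:first} to the union gives
$\E X(\Psi,\kappa)^2=W(\Psi,\kappa)^2+O(\eps+p^{-m}/N)$. The lemma follows.
\end{proof}

In odd or zero characteristic, the forms $x+\omega\cdot h$,
$\omega\in\{0,1\}^s$, contain no $3$-AP. Indeed, each coordinate of
$\omega-2\omega'+\omega''$ lies in $[-2,2]$, and it vanishes only if the three
entries agree. We shall also use the expansion
\begin{equation}\label{e:cube}
 \|\nu-1\|_{U^s}^{2^s}=\sum_{\Omega\subseteq\{0,1\}^s}(-1)^{|\Omega|}\,
 \E_{x,h}\prod_{\omega\in\Omega}\nu(x+\omega\cdot h).
\end{equation}

\begin{prop}\label{p:gowers}
For $k\ge3$ and $s\ge2$ there are $c,C>0$ with the following property. Let $G$
be a finite field of characteristic at least $k$ and sufficiently large order
$N$, with $\beta_k(G)\ge N^{-c}$. Then $G$ has a $k$-AP-free subset $A$ of
density at least $\frac12\beta_k(G)^Ce^{-\sqrt{\log N}}$ with
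$\|\nu_A-1\|_{U^s}\le(\log N)^{-c}$.
\end{prop}

\begin{proof}
Use Theorem \ref{t:local} with one colour, $w=0$ and $m=\max(k,2^{s+1})$. With
$C$ as in that theorem, take
\[
 \eps=(\log N)^{-1/(2C)},\qquad p=\beta_k(G)^Ce^{-\sqrt{\log N}}.
\]
If $c\le1/(4mC)$ and $N$ is large, then $p^{-m}/N\le N^{-1/2}\le\eps$. Let $A$
be the resulting random $k$-AP-free set, and put $\nu=p^{-1}1_A$.

By Lemma \ref{l:second}, each average on the right of \eqref{e:cube} differs
from $1$ by $O(\eps^{1/2})$ in expected absolute value. The signs sum to zero.
So in some outcome
\[
 \eta:=\|\nu-1\|_{U^s}=O\big(\eps^{1/2^{s+1}}\big).
\]
The mean $M=|A|/(pN)$ of $\nu$ satisfies $|M-1|\le\eta\le1/2$. Hence $A$ has
density at least $p/2$, and
$\|\nu_A-1\|_{U^s}=M^{-1}\|\nu-M\|_{U^s}\le4\eta$. This is at most
$(\log N)^{-c}$ if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Proposition \ref{p:gowers} with $k=3$ and $G=\Z_N$, and use
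\eqref{e:behrend}.
\end{proof}

For the next two theorems we treat all systems at once.

\begin{prop}\label{p:diag}
Fix $k,\Sigma,w$. Let $\alpha_N$ satisfy \eqref{e:density}, and put
$p=\alpha_N/|\Sigma|$. For each prime $N$ there are disjoint sets
$S_\sigma\subseteq\Z_N$ such that
\[
 X(\Psi,\kappa)\to W(\Psi,\kappa)\qquad(N\to\infty)
\]
for every system $\Psi$ and every $\kappa\colon\Psi\to\Sigma$. Moreover, there
is no $k$-AP in $S_{\sigma_0}\times\dots\times S_{\sigma_{k-1}}$ whenever
$w(\sigma_0,\dots,\sigma_{k-1})=0$.
\end{prop}

\begin{proof}
Enumerate the countably many pairs $(\Psi,\kappa)$, and consider the first
$j$. For large $N$, reduction modulo $N$ keeps the members of each of these
systems distinct and nonconstant, and creates no new $k$-APs. Choose $m$ so
that Lemma \ref{l:second} applies to all of them. Let $C$ be as in Theorem
\ref{t:local}, and take $\eps=(\log N)^{-1/(2C)}$.

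By \eqref{e:density} and \eqref{e:behrend}, our $p$ is allowed in Theorem
\ref{t:local} for large $N$, and $p^{-m}/N\to0$. By Lemma \ref{l:second} and
Markov's inequality, there is an $N_j$ such that for $N\ge N_j$ some outcome
of positive probability has $|X-W|\le1/j$ for all $j$ pairs. We may assume
$N_1<N_2<\cdots$. Use such an outcome for $N_j\le N<N_{j+1}$, and use empty
sets for $N<N_1$.
\end{proof}

Taking $\Psi=\{x_1\}$ shows that each $S_\sigma$ has density $(1+o(1))p$. So
$S=\bigcup_\sigma S_\sigma$ has density $(1+o(1))\alpha_N$. Summing over
colourings gives
\begin{equation}\label{e:limit}
 \Lambda_\Psi(\nu_S)\to\E_\kappa W(\Psi,\kappa),
\end{equation}
where $\kappa\colon\Psi\to\Sigma$ is a uniformly random colouring.

\begin{proof}[Proof of Theorem \ref{t:all}]
Take one colour and $w=0$ in Proposition \ref{p:diag}, and use
\eqref{e:limit}. The statement about Gowers norms follows from \eqref{e:cube}.
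\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cfz}]
Let $\Sigma=\{1,\dots,r\}$. Put $\chi(1)=1$ and $\chi(\sigma)=-1/(r-1)$ for
$\sigma\ne1$. Then $|\chi|\le1$, $\E\chi=0$ and $\E\chi^2=1/(r-1)$. Apply
Proposition \ref{p:diag} with
\[
 w(\sigma_0,\dots,\sigma_{k-1})
 =\big(1-\chi(\sigma_0)\cdots\chi(\sigma_{k-1})\big)^{1/2}.
\]
Let $S_N$ be the union of the colour classes, and let $A_N$ be the class of
colour $1$. Since $w(1,\dots,1)=0$, part (i) holds.

In a torsion-free group, the underlying set of a $k$-AP arises from exactly
two ordered $k$-APs. Let $Q$ range over these underlying sets in $\Psi$, and
let $\cE$ range over all families of them. By \eqref{e:limit},
\begin{equation}\label{e:families}
 \lim\Lambda_\Psi(\nu_{S_N})
 =\E_\kappa\prod_Q\Big(1-\prod_{\psi\in Q}\chi(\kappa(\psi))\Big)
 =\sum_{\cE}(-1)^{|\cE|}\prod_{\psi\in\Psi}\E\big[\chi^{\deg_\cE\psi}\big],
\end{equation}
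where $\deg_\cE\psi$ is the number of members of $\cE$ containing $\psi$. A
term vanishes if some degree equals $1$. For collapsible $\Psi$, only
$\cE=\emptyset$ remains, and the limit is $1$.

It remains to find the $k$-APs in $\Psi_k$. The form $\psi_{j,\omega}$
involves exactly one of $x_i^{(0)},x_i^{(1)}$ for each $i\ne j$, and neither
for $i=j$. So the forms correspond to the edges of the cube $\{0,1\}^k$, with
$\psi_{j,\omega}$ the edge at $\omega$ in direction $j$. Each vertex $\omega$
gives a $k$-AP $Q_\omega=\{\psi_{1,\omega},\dots,\psi_{k,\omega}\}$. We claim
that there are no others.

Consider three consecutive terms of a $k$-AP in $\Psi_k$, with directions
$j,j',j''$. Setting $x_i^{(0)}=x_i^{(1)}$ for all $i$ shows that
$j-2j'+j''=0$. For no $i$ can both $x_i^{(0)}$ and $x_i^{(1)}$ occur in these
three forms, since one of the two variables would occur in exactly one form
and could not cancel. In particular, $j=j'$ would make the three forms equal.
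So the directions form a $k$-AP in $\{1,\dots,k\}$, and after reversing the
order they are $1,\dots,k$. Now fix $i$. Two terms with directions different
from $i$ and at most $2$ apart use the same one of $x_i^{(0)},x_i^{(1)}$.
Hence all terms with directions different from $i$ do. This proves the claim.

Families $\cE$ in $\Psi_k$ thus correspond to sets of vertices of the cube. A
form has degree $1$ exactly when its edge joins that set to its complement.
The cube is connected, so the only families with no form of degree $1$ are the
empty family and the family of all $2^k$ progressions. The latter covers every
form exactly twice. Hence every proper subsystem of $\Psi_k$ is collapsible,
which completes (ii). For $\Psi_k$ itself, \eqref{e:families} equals
$1+(\E\chi^2)^{k2^{k-1}}$, which is (iii).
\end{proof}

\section{Any power saving suffices}

We modify the Cauchy--Schwarz argument of \cite{CFZ2}. We use H\"older's
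inequality with a large exponent, in the spirit of Kelley and Meka \cite{KM},
so that each step loses only a small power of the density.

\begin{prop}\label{p:holder}
Let $\Psi=\{\psi_0,\dots,\psi_r\}$, $r\ge1$, consist of pairwise linearly
independent integer linear forms. Let $a\ge2$ be an integer, and let $N$ be a
prime that is large in terms of $\Psi$. If $0<\alpha\le1$ and
$\nu\colon\Z_N\to[0,1/\alpha]$ satisfies $\|\nu-1\|_{U^{ar}}\le1$, then
\[
 |\Lambda_\Psi(\nu)-1|\le(r+1)\,2^r\,\alpha^{-r/2^a}\,\|\nu-1\|_{U^{ar}}.
\]
\end{prop}

\begin{proof}
By telescoping, $\Lambda_\Psi(\nu)-1$ is a sum of $r+1$ averages
$\E_x\prod_if_i(\psi_i(x))$, in which one $f_i$ is $\nu-1$ and each of the
others is $1$ or $\nu$. Consider one such average, and relabel so that
$f_0=\nu-1$.

For $1\le i\le r$, choose an integer vector $v_i$ with $\psi_i(v_i)=0$ and
$\psi_j(v_i)\ne0$ for all $j\ne i$. This is possible because the rational
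vector space $\ker\psi_i$ is not a finite union of proper subspaces. For large
$N$, the numbers $\psi_j(v_i)$ with $j\ne i$ remain nonzero modulo $N$.

Put $n=2^a$. For $0\le j\le r$, for $h=(h_1,\dots,h_j)\in(\Z_N^a)^j$ and for
$\omega\in(\{0,1\}^a)^j$, write
$z_\omega=x+\sum_{i\le j}(\omega_i\cdot h_i)v_i$. Define
\[
 Q_j=\E_{x,h}\prod_\omega\Big(f_0(\psi_0(z_\omega))
 \prod_{i>j}f_i(\psi_i(z_\omega))\Big).
\]
Then $Q_0$ is the average to be bounded, and $Q_r=\|f_0\|_{U^{ar}}^{n^r}$.

For $j<r$, write the integrand of $Q_j$ as $B(x,h)V(x,h)$, where
$B=\prod_\omega f_{j+1}(\psi_{j+1}(z_\omega))$ and $V$ is the product of the
other factors. We have $0\le B\le\alpha^{-n^j}$. Also $\E B\le2^{n^j}$,
because $\E B$ equals $\|f_{j+1}\|_{U^{aj}}^{n^j}$ if $j\ge1$, and $\E f_1$ if
$j=0$. Finally, $B$ is invariant under $x\mapsto x+yv_{j+1}$. H\"older's
inequality gives
\[
 |Q_j|^n\le(\E B)^{n-1}\,
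 \E_{x,h}\,B\,\big|\E_{y\in\Z_N}V(x+yv_{j+1},h)\big|^n
 \le2^{n^{j+1}}\alpha^{-n^j}Q_{j+1}.
\]
In the last step we bounded the average over $y$ by the $U^a$ norm in $y$.
Thus $|Q_j|^{1/n^j}\le2\alpha^{-1/n}|Q_{j+1}|^{1/n^{j+1}}$. Iterating gives
$|Q_0|\le2^r\alpha^{-r/n}\|f_0\|_{U^{ar}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:power}]
The forms in $\Psi_k$ have different sets of variables, so they are pairwise
linearly independent. Put $r=k2^{k-1}-1$, choose $a\ge2$ with
$r/2^a\le\gamma$, and let $s=ar$. By Proposition \ref{p:holder} and the
monotonicity of the Gowers norms, $\Lambda_\Psi(\nu_S)\to1$ for every
$\Psi\subseteq\Psi_k$ with $|\Psi|\ge2$. For $|\Psi|\le1$ we have
$\Lambda_\Psi(\nu_S)=1$.
\end{proof}

\section{Two further consequences}\label{s:further}

\subsection{Hypergraphs}

For even $\ell\ge2$ and $f\colon V^{k-1}\to\mathbb R$, the $\ell$-box norm is
defined by
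\[
 \|f\|_{\square_\ell}^{\ell^{k-1}}
 =\E\prod_{\omega\in\{1,\dots,\ell\}^{k-1}}
 f\big(x_1^{(\omega_1)},\dots,x_{k-1}^{(\omega_{k-1})}\big),
\]
where the $x_i^{(t)}\in V$ are independent and uniform. Dodos and
Kanellopoulos \cite[Corollary 4.5]{DK} obtain dense models in the box norm
under the hypothesis $\|\nu-1\|_{\square_4}=o(1)$. The next corollary shows
that no hypothesis of this kind gives a relative simplex removal lemma. A
\emph{simplex} in a $(k-1)$-uniform hypergraph is a set of $k$ vertices all of
whose $(k-1)$-subsets are edges.

\begin{cor}
For each $k\ge3$ there are $k$-partite $(k-1)$-uniform hypergraphs, with parts
of prime size $N\to\infty$, having the following properties. Every edge lies
in exactly one simplex. For each $j$, the edges missing the $j$-th part have
density $\alpha=N^{-o(1)}$, and their normalized indicator $\nu_j$ satisfies
$\|\nu_j-1\|_{\square_\ell}\to0$ for every even $\ell$.
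\end{cor}

There are only $\alpha N^{k-1}=o(\alpha^kN^k)$ simplices here, yet one must
delete a proportion $1/k$ of the edges to destroy them all.

\begin{proof}
We use the standard encoding of progressions as simplices, as in \cite{CFZ}.
Take $A_N$ from Theorem \ref{t:all}, let each part be a copy of $\Z_N$, and
let $(x_i)_{i\ne j}$ be an edge when $\sum_i(i-j)x_i\in A_N$. As $j$ increases
by one, this sum changes by $-\sum_ix_i$. So $(x_1,\dots,x_k)$ is a simplex
exactly when $\sum_ix_i=0$ and one of its faces is an edge. Hence every edge
lies in exactly one simplex.

For fixed $j$, the forms $\sum_{i\ne j}(i-j)x_i^{(\omega_i)}$ with
$1\le\omega_i\le\ell$ contain no $3$-AP. Expand the box norm as in
\eqref{e:cube} and apply Theorem \ref{t:all}.
\end{proof}

\subsection{Vector spaces}

In $\F_P^n$, the Gowers--Green question turns out to be equivalent to a bound
of cap set type.

\begin{cor}
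Fix $k\ge3$ and a prime $P\ge k$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $\beta_k(\F_P^n)\le P^{-cn}$ for all large
$n$.
\item[(ii)] There are $s\ge2$ and $\eta>0$ such that, for all large $n$, every
nonempty $A\subseteq\F_P^n$ with $\|\nu_A-1\|_{U^s}\le\eta$ contains a $k$-AP.
\end{enumerate}
\end{cor}

\begin{proof}
Put $N=P^n$. That (i) implies (ii) is essentially Shao's observation
\cite{Sh}. If $A$ has density $\alpha$ and $\|\nu_A-1\|_{U^s}\le1$, then the
terms with $h=0$ give
\[
 2^{2^s}\ge\|\nu_A\|_{U^s}^{2^s}\ge N^{-s}\alpha^{1-2^s}.
\]
Hence $\alpha\ge\frac14N^{-s/(2^s-1)}$, which exceeds $N^{-c}$ when $s$ and
$n$ are large.

If (i) fails, then for every $c>0$ we have $\beta_k(\F_P^n)\ge N^{-c}$ for
infinitely many $n$. Identify $\F_P^n$ with the additive group of the field of
order $N$. Proposition \ref{p:gowers} then contradicts (ii), for every $s$ and
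$\eta$.
\end{proof}

\subsection{A remaining question}

Our results do not determine the best rate of uniformity for a fixed order
$s\ge3$. Theorem \ref{t:main} gives $3$-AP-free sets of density $\alpha$ with
$\|\nu_A-1\|_{U^s}\le(\log(1/\alpha))^{-c_s}$. We do not know whether one can
achieve $\alpha^{\gamma_s}$ for some $\gamma_s>0$. By Theorem \ref{t:power},
any such exponents must tend to $0$ as $s\to\infty$.

\begin{thebibliography}{99}

\bibitem{Be} F.~A. Behrend, \emph{On sets of integers which contain no three
terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32}
(1946), 331--332.

\bibitem{BB} P. Bennett and T. Bohman, \emph{A note on the random greedy
independent set algorithm}, Random Structures Algorithms \textbf{49} (2016),
479--502.

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi
theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.

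\bibitem{CFZ2} D. Conlon, J. Fox and Y. Zhao, \emph{Linear forms from the
Gowers uniformity norm}, arXiv:1305.5565.

\bibitem{DK} P. Dodos and V. Kanellopoulos, \emph{Uniformity norms, their
weaker versions, and applications}, Acta Arith. \textbf{203} (2022), 251--270.

\bibitem{EG} J.~S. Ellenberg and D. Gijswijt, \emph{On large subsets of
$\F_q^n$ with no three-term arithmetic progression}, Ann. of Math.
\textbf{185} (2017), 339--343.

\bibitem{Go} W.~T. Gowers, \emph{Decompositions, approximate structure,
transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc.
\textbf{42} (2010), 573--606.

\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long
arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions},
Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

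\bibitem{SSTZ} A. Sah, M. Sawhney, J. Tidor and Y. Zhao, \emph{A
counterexample to the Bollob\'as--Riordan conjectures on sparse graph limits},
arXiv:2003.05272.

\bibitem{Sh} X. Shao, \emph{Gowers-uniform sets with few arithmetic
progressions}, arXiv:2611.29676.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge
University Press, 2006.

\end{thebibliography}

\end{document}
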